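\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\up}{\NN^{\NN\uparrow}}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\OCA}{\mathrm{OCA}}
\newcommand{\Cstar}{\mathrm C^*}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{questioni}[theoremi]{Question}
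\newtheorem{question}[theorem]{Question}
\newtheorem*{claim}{Claim}

\title[Calkin algebras of semifinite von Neumann algebras]{Calkin algebras of semifinite von Neumann algebras: a set theoretical dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a properly infinite semifinite von Neumann algebra with separable predual, and let $\Q(N)$ be its quotient by the closed ideal generated by the projections of finite trace. We prove that the Open Coloring Axiom implies that every $^*$-homomorphism from a properly infinite von Neumann algebra into $\Q(N)$ lifts to a $^*$-homomorphism into $N$, after conjugation by a partial isometry. For factors of type $\mathrm{II}_\infty$ this describes all $^*$-homomorphisms $\Q(M)\to\Q(N)$ and gives $\Out(\Q(M))\cong\Out(M)$. Under the Continuum Hypothesis these conclusions fail. This answers a question of Vignati, and extends the theorems of Farah and Vaccaro on the Calkin algebra to all infinite semifinite factors with separable predual.
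\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the influence of set theory on the Calkin algebras of semifinite von Neumann algebras. Throughout, $N$ is a nonzero properly infinite von Neumann algebra with separable predual, and $\tau$ is a faithful normal semifinite trace on $N$. The projections of finite trace generate a norm closed ideal $\K_\tau$. We write $\Q(N)=N/\K_\tau$, and $\pi$ for the quotient map. If $N=\B(H)$ this is the Calkin algebra $\Q(H)$. If $N$ is a factor of type $\mathrm{II}_\infty$, it is the algebra on which Breuer's real valued index is defined \cite{Breuer}.

Two lines of research lead to our problem:
\begin{enumerate}
\item[(i)] the study of automorphisms and endomorphisms of $\Q(H)$;
\item[(ii)] the rigidity theory of coronas of separable $\Cstar$-algebras.
\end{enumerate}

(i) Brown, Douglas and Fillmore \cite{BDF} asked whether $\Q(H)$ has outer automorphisms. Phillips and Weaver \cite{PW} constructed some from the Continuum Hypothesis ($\CH$), and Farah \cite{FarahC} proved that there are none under the Open Coloring Axiom ($\OCA$). Vaccaro \cite{Vaccaro} later showed that under $\OCA$ every endomorphism of $\Q(H)$ is unitarily equivalent to one induced by an endomorphism of $\B(H)$.

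(ii) Coskey and Farah \cite{CF} conjectured that Forcing Axioms make the coronas of all separable $\Cstar$-algebras rigid. After the work in \cite{Thesis} and \cite{MV}, Vignati \cite{VigRig} proved that $\OCA$ and Martin's Axiom imply that all automorphisms of these coronas have a Borel graph. To pass from a Borel graph to a lift which is a $^*$-homomorphism one has to solve a problem in Ulam stability, and this is not always possible \cite{AFT}. The survey \cite{Survey} covers the area.

Factors of type $\mathrm{II}_\infty$ belong to neither setting, since for them $\K_\tau$ is not even $\sigma$-unital. Still, Eagle and Vignati \cite{EV} showed that their Calkin algebras are countably degree-1 saturated, as coronas of $\sigma$-unital algebras are. This led to the following question \cite[Chapter 6]{Thesis}.

\begin{questioni}[Vignati]\label{q:main}
For a $\mathrm{II}_\infty$ factor $M$ with separable predual, is the existence of an outer automorphism of $\Q(M)$ independent from $\ZFC$?
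\end{questioni}

We answer it by proving a lifting theorem for arbitrary $^*$-homomorphisms. Let $M$ be a unital $\Cstar$-algebra. Call a $^*$-homomorphism $\Phi\colon M\to\Q(N)$ \emph{trivial} if there are a $^*$-homomorphism $\theta\colon M\to N$ and $w\in\Q(N)$ such that
\[
w^*w=\Phi(1)\qquad\text{and}\qquad \pi(\theta(x))=w\Phi(x)w^*\quad\text{for all }x\in M.
\]
The partial isometry $w$ accounts for the Fredholm index, and is needed already for $\Q(H)$.

\begin{theoremi}\label{thm:main}
Assume $\OCA$. Let $M$ be a properly infinite von Neumann algebra, or the multiplier algebra of a stable $\Cstar$-algebra. Then every $^*$-homomorphism $M\to\Q(N)$ is trivial.
\end{theoremi}

There is no separability or amenability assumption on $M$, which may be of type III, and there is no assumption on the kernel. The theorems of Farah and Vaccaro correspond to the case where $M=N=\B(H)$ and the kernel is $\K(H)$. Our proof does not use them. For factors of type $\mathrm{II}_\infty$ we obtain a complete description of the morphisms between the quotients.

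\begin{theoremi}\label{thm:factors}
Assume $\OCA$. Let $M$ and $N$ be $\mathrm{II}_\infty$ factors with separable preduals, and let $\Phi\colon\Q(M)\to\Q(N)$ be a unital $^*$-homomorphism. Then $\Phi$ is unitarily equivalent to the map induced by a unital normal $^*$-homomorphism $\theta\colon M\to N$ which sends finite projections to finite projections. Such a $\theta$ is unique up to unitary equivalence, and it is an isomorphism if and only if $\Phi$ is. In particular
\[
\Out(\Q(M))\cong\Out(M).
\]
\end{theoremi}

The other side of the dichotomy is easier, and follows from known constructions.

\begin{theoremi}\label{thm:CH}
Assume $\CH$, and let $M$ be a nonzero properly infinite von Neumann algebra with separable predual.
\begin{enumerate}
\item If $M$ is a $\mathrm{II}_\infty$ factor, then $\Q(M)$ has $2^{\mathfrak c}$ automorphisms.
\item There is a nontrivial $^*$-homomorphism $M\to\Q(N)$.
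\end{enumerate}
\end{theoremi}

The answer to Question~\ref{q:main} therefore depends on $M$ in the following way.

\begin{corollaryi}\label{cor:answer}
Let $M$ be a $\mathrm{II}_\infty$ factor with separable predual. If $M$ has an outer automorphism, then so does $\Q(M)$, in $\ZFC$. If $M$ has none, then $\Q(M)$ has outer automorphisms under $\CH$ and has none under $\OCA$. Both cases occur.
\end{corollaryi}

Theorem~\ref{thm:main} also shows that under $\OCA$ embeddings between the quotients detect embeddings between $\mathrm{II}_1$ factors (Theorem~\ref{thm:emb}). For example, with $R$ the hyperfinite $\mathrm{II}_1$ factor, it is independent from $\ZFC$ whether $\Q(L(\mathbb F_2)\vt\B(H))$ embeds into $\Q(R\vt\B(H))$.

The known rigidity proofs cut the domain into finite-dimensional or separable blocks, lift on these, and then appeal to Ulam stability. Here the blocks would be $\mathrm{II}_1$ factors. They are not separable in norm, and, not being nuclear, they are not Ulam stable with respect to von Neumann algebras \cite{UlamNuc}. We avoid them altogether. Set theory is applied only to one copy of $\B(H)$ in $M$, chosen so that its minimal projections are equivalent to $1$. The restriction of $\Phi$ to this copy is typically injective, so we need a lifting theorem for $\B(H)$ itself rather than for a quotient of it. Once this copy is lifted, its commutant in $N$ meets $\K_\tau$ trivially, and this forces all of $M$ to lift. The lifting theorem for $\B(H)$ rests on the fact that the norm of $\Q(N)$ is a decreasing limit of weakly lower semicontinuous seminorms. This makes the relevant colorings open and allows us to average lifts.

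\subsection{Structure of the paper}
Section~\ref{s:prel} contains the preliminaries, and Section~\ref{s:CH} the proof of Theorem~\ref{thm:CH}. In Section~\ref{s:approx} we show, in $\ZFC$, how to improve approximate lifts. In Section~\ref{s:FA} we obtain such lifts from $\OCA$ and deduce the remaining results. Section~\ref{s:q} lists two open questions.

\section{Preliminaries and notation}\label{s:prel}

The unit ball of a normed space $X$ is $X_{\le1}$, and cpc stands for completely positive contractive. The weak topology of a von Neumann algebra is always the $\sigma$-weak one. The ball $N_{\le 1}$ is compact and metrizable in the weak topology. It is Polish in the $\sigma$-strong$^*$ topology, in which multiplication is continuous, and the two topologies have the same Borel sets. Integrals are weak integrals.

We put $H=\ell^2(\NN)$ and $\B=\B(H)$, with matrix units $e_{ij}$. Let $p_n=\sum_{i<n}e_{ii}$ and $\B_n=(1-p_n)\B(1-p_n)$. By $\up$ we denote the set of nondecreasing $f\colon\NN\to\NN$ with $f(i)\ge i$ for all $i$, and $\le^*$ is eventual domination. For $f\in\up$ let
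\[
S_f=\{x\in\B : x_{ij}=0\text{ whenever }\max(i,j)>f(\min(i,j))\}.
\]
The union of the spaces $S_f$ is norm dense in $\B$: given $\delta>0$, delete from the $i$-th row and column of $x$ tails of norm less than $2^{-i}\delta$. The \emph{intervals of $f$} are the sets $[m_j,m_{j+1})$, where $m_0=0$ and $m_{j+1}=f(m_j)+1$. Every element of $S_f$ is block tridiagonal with respect to them.

\subsection{Set theory}
Todor\v cevi\'c's axiom $\OCA$ is consistent relative to $\ZFC$, and implies that every subset of $\NN^\NN$ of size $\aleph_1$ is $\le^*$-bounded \cite{Todorcevic}. By \cite{Moore} it is equivalent to the following statement, known as $\OCA_\infty$. Let $X$ be a separable metrizable space, and let $K^0\supseteq K^1\supseteq\cdots$ be open subsets of the set $[X]^2$ of unordered pairs. Then one of the following holds:
\begin{itemize}
\item $X=\bigcup_nY_n$, where $[Y_n]^2\cap K^n=\emptyset$ for all $n$;
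\item there are an uncountable $Z\subseteq2^\NN$ and an injection $\zeta\colon Z\to X$ with $\{\zeta(a),\zeta(b)\}\in K^{\Delta(a,b)}$ for all distinct $a,b\in Z$, where $\Delta(a,b)=\min\{n:a(n)\ne b(n)\}$.
\end{itemize}
An infinite subset of $2^\NN$ contains pairs with arbitrarily large $\Delta$. This gives the form that we use.

\begin{lemma}\label{lem:OCA}
Assume $\OCA$, and let $X$ and $K^n$ be as above. Suppose that every $Y\subseteq X$ of size $\aleph_1$ with $[Y]^2\subseteq K^0$ has an infinite subset $Y'$ such that $[Y']^2\cap K^n=\emptyset$ for some $n$. Then $X=\bigcup_nY_n$, where $[Y_n]^2\cap K^n=\emptyset$ for all $n$.\qed
\end{lemma}

We need two facts from descriptive set theory. A compact subset of a product of two compact metrizable spaces has a Borel uniformization \cite[Theorem 18.18]{Kechris}. The second fact follows from the usual combinatorial description of comeager sets, see \cite[Theorem 2.1.1]{Thesis}.

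\begin{lemma}\label{lem:comeager}
Let $X_k$ be nonempty finite sets and let $\mathcal G\subseteq\prod_kX_k$ be comeager. There are an infinite $L\subseteq\NN$ and $t\in\prod_{k\notin L}X_k$ such that every extension of $t$ belongs to $\mathcal G$.\qed
\end{lemma}

\subsection{The quotient norm}
For $n\in\NN$ and $x\in N$ define
\[
\nu_n(x)=\sup\Big\{|\tau(xz)| : z\in N,\ \tau(|z|)\le1,\ \norm z\le\tfrac1{n+1}\Big\}.
\]
These are normalized Ky Fan norms, see \cite{FK}.

\begin{lemma}\label{lem:nu}
\begin{enumerate}
\item Each $\nu_n$ is a weakly lower semicontinuous seminorm. We have $\nu_{n+1}(x)\le\nu_n(x)\le\norm x$ and $\nu_n(axb)\le\norm a\,\nu_n(x)\norm b$.
\item $\norm{\pi(x)}=\lim_n\nu_n(x)$. Also, $x\in\K_\tau$ if and only if $\tau(1_{(c,\infty)}(|x|))<\infty$ for all $c>0$.
\item Let $\omega\mapsto x_\omega$ be a bounded Borel map from a probability space to $N$, and let $a\in\Q(N)$. If $\norm{\pi(x_\omega)-a}\le\e$ almost everywhere, then $\norm{\pi(\int x_\omega\,d\omega)-a}\le\e$.
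\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear from the definition.

(2) If $p$ is a projection then $\nu_n(p)\le\tau(p)/(n+1)$. Hence $\lim_n\nu_n$ vanishes on $\K_\tau$, and $\lim_n\nu_n(x)\le\norm{\pi(x)}$. Write $x=v|x|$ and $e=1_{(c,\infty)}(|x|)$. If $\tau(e)<\infty$ then $\norm{\pi(x)}\le\norm{x(1-e)}\le c$. If $\tau(e)=\infty$, choose a projection $e'\le e$ with $n+1\le\tau(e')<\infty$. Then $z=e'v^*/\tau(e')$ shows that $\nu_n(x)\ge c$. Both assertions follow.

(3) Subtracting a lift of $a$, assume that $a=0$. Now $\nu_n(\int x_\omega\,d\omega)\le\int\nu_n(x_\omega)\,d\omega$, and dominated convergence applies.
\end{proof}

By (2), if $e\in N$ is a projection then the ideal associated with the trace of $eNe$ is $\K_\tau\cap eNe$. So $\Q(eNe)=\pi(e)\Q(N)\pi(e)$.

\begin{lemma}\label{lem:uniform}
Let $S\subseteq\B$ be a weakly closed subspace with $p_nSp_n\subseteq S$ for all $n$. Let $T\colon\B\to N$ be a normal linear map with $\norm{\pi(T(x))}<\e$ for all $x\in S_{\le1}$. Then there is $n$ such that $\nu_n(T(z))\le\e$ for all $z\in S_{\le1}\cap\B_n$.
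\end{lemma}

\begin{proof}
The weakly compact set $S_{\le1}$ is covered by the closed sets $C_k=\{x\in S_{\le1}:\nu_k(T(x))\le\e\}$. By the Baire Category Theorem some $C_k$ has an interior point $x_0$. On $S_{\le1}$ the weak topology is that of entrywise convergence. So there is $n\ge k$ such that $C_k$ contains every $x\in S_{\le1}$ with $p_nxp_n=p_nx_0p_n$. If $z\in S_{\le1}\cap\B_n$, then both $p_nx_0p_n\pm z$ are in $C_k$, and $z$ is half their difference.
\end{proof}

\subsection{Properly infinite algebras and relative commutants}\label{ss:pinf}
Let $M$ be a properly infinite von Neumann algebra or the multiplier algebra of a stable $\Cstar$-algebra. There are isometries $t_i\in M$ with $\sum_it_it_i^*=1$, where the sum converges strongly, respectively strictly. They define unital $^*$-homomorphisms
\[
\alpha\colon M\to M,\quad\alpha(x)=\sum_it_ixt_i^*,\qquad\qquad\beta\colon\B\to M,\quad\beta(e_{ij})=t_it_j^*.
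\]
Their ranges commute, and $\alpha(x)\beta(e_{00})=t_0xt_0^*$. In the von Neumann case $\beta$ is normal, and $M$ is generated by $\beta(\B)$ and $\beta(\B)'\cap M$. We will use that every $^*$-homomorphism from a $\sigma$-finite properly infinite von Neumann algebra into $N$ is normal (\cite{FF}, \cite[Theorem V.5.1]{Takesaki}).

Part (2) of the next lemma is a case of the Johnson--Parrott theorem \cite{JP} and of its semifinite versions \cite{KW,PR}. We need the quantitative form (1).

\begin{lemma}\label{lem:JP}
\begin{enumerate}
\item Let $\rho\colon\B\to N$ be a unital normal $^*$-homomorphism. Suppose that $y\in N_{\le1}$ and $\norm{\pi([y,\rho(x)])}<\e$ for all $x\in\B_{\le1}$. Then there is a contraction $y'\in\rho(\B)'\cap N$ with $\norm{\pi(y-y')}\le3\e$.
\item Let $M$ be a properly infinite von Neumann algebra and $\theta\colon M\to N$ a unital normal $^*$-homomorphism. Then $\pi$ maps $\theta(M)'\cap N$ isomorphically onto $\pi(\theta(M))'\cap\Q(N)$.
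\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma~\ref{lem:uniform} to $S=\B$ and $T(x)=[y,\rho(x)]$, and obtain $n$. Let $s\in\B$ be an isometry with $ss^*=1-p_n$. Choose $k\ge n$ so that $\nu_k(T(s))\le\e$ and $\nu_k(T(s^*))\le\e$. Since $x=s^*(sxs^*)s$, the Leibniz rule gives $\nu_k(T(x))\le3\e$ for all $x\in\B_{\le1}$. Let $y_m$ be the average of $\rho(u)y\rho(u)^*$ over the compact group of unitaries $u$ that are the identity on $(1-p_m)H$. Then $\nu_k(y-y_m)\le3\e$. A weak cluster point $y'$ of $(y_m)$ commutes with every $\rho(e_{ij})$, and satisfies $\nu_k(y-y')\le3\e$.

(2) Put $\rho=\theta\beta$ and $C=\rho(\B)'\cap N$. A nonzero projection $e\in C$ is the sum of the equivalent projections $e\rho(e_{ii})$, so it has infinite trace. By Lemma~\ref{lem:nu}(2), $C\cap\K_\tau=0$. The algebra $\pi(C)$ is closed, and by (1) it is dense in $\pi(\rho(\B))'\cap\Q(N)$, so the two are equal.

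Now let $c\in\Q(N)$ commute with $\pi(\theta(M))$, and write $c=\pi(y)$ with $y\in C$. If $m\in\beta(\B)'\cap M$, then $[y,\theta(m)]\in C\cap\K_\tau=0$. Thus $y$ commutes with $\theta(M)$.
\end{proof}

\section{The consequences of $\CH$}\label{s:CH}

\subsection{Many automorphisms}
We follow Farah's construction of outer automorphisms of $\Q(H)$ from coherent families of diagonal unitaries \cite[\S1]{FarahC}, see also \cite{CF}. The one additional point is that elements of a $\mathrm{II}_\infty$ factor are block tridiagonal modulo $\K_\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:CH}(1)]
Write $M=P\vt\B$ with $P$ a $\mathrm{II}_1$ factor, and identify $\B$ with $1\otimes\B$. For $f\in\up$ let $M_f\subseteq M$ consist of the matrices over $P$ which vanish at the entries prescribed in the definition of $S_f$. Put $\Q_f=\pi(M_f)$. As $p_n\in\K_\tau$, if $f\le^*g$ then $\Q_f\subseteq\Q_g$.

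Given $x\in M$, choose $0=m_0<m_1<\cdots$ such that $(1-p_{m_{j+1}})xp_{m_j}$ and $p_{m_j}x(1-p_{m_{j+1}})$ have $L^2(\tau)$-norm at most $2^{-j}$. The block tridiagonal part $x'$ of $x$, for the intervals $[m_j,m_{j+1})$, is bounded and lies in some $M_f$. Moreover $\tau(|x-x'|^2)<\infty$, so $x-x'\in\K_\tau$. Hence $\Q(M)=\bigcup_f\Q_f$.

For $d\in\mathbb R^\NN$ let $u_d$ be the diagonal unitary whose $n$-th entry is $\exp(i\sum_{k<n}d(k))$. Let
\[
|d|_f=\sup_n\sum_{k=n}^{f(n)}|d(k)|,\qquad Z_f=\Big\{d:\lim_n\sum_{k=n}^{f(n)}|d(k)|=0\Big\}.
\]
Then $(Z_f,|\cdot|_f)$ is a Banach space, $|1_{[n,\infty)}d|_f\to0$ for $d\in Z_f$, and $f\le^*g$ implies $Z_g\subseteq Z_f$. If $d\in Z_f$ and $x\in M_f$, then $[u_d,x]$ is block tridiagonal for the intervals of $f$, and the norms of its blocks tend to $0$. So $\pi(u_d)$ commutes with $\Q_f$.

On the other hand, let $c\in Z_f$ equal $1/(j+1)$ at the first point of the $j$-th interval of $f$, and $0$ elsewhere. The entries of $u_c$ do not converge. So $u_c$ fails to commute modulo the compacts with some permutation unitary, and $\pi(u_c)$ is not central in $\Q(M)$. Using $\CH$, we can therefore choose a $\le^*$-increasing cofinal sequence $(f_\xi)_{\xi<\omega_1}$ in $\up$, and $c_\xi\in Z_{f_\xi}$, such that $\pi(u_{c_\xi})$ does not commute with $\Q_{f_{\xi+1}}$.

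We define $d_s$ for $s\in2^{<\omega_1}$ so that $d_s-d_{s\rs\xi}\in Z_{f_\xi}$ for all $\xi<|s|$. Let $d_\emptyset=0$, $d_{s^\frown0}=d_s$ and $d_{s^\frown1}=d_s+c_{|s|}$. If $|s|$ is a limit ordinal, take $\xi_j$ increasing to $|s|$, write $d^j=d_{s\rs\xi_j}$, and put
\[
d_s=d^0+\sum_j1_{[n_j,\infty)}(d^{j+1}-d^j).
\]
Here $n_j\ge j$ is so large that the $j$-th summand has $|\cdot|_{f_{\xi_l}}$-norm at most $2^{-j}$ for all $l\le j$. Then $d_s-d^l\in Z_{f_{\xi_l}}$ for all $l$, which gives the required property.

For $b\in2^{\omega_1}$ define $\Phi_b$ to be $\Ad\pi(u_{d_{b\rs\xi}})$ on $\Q_{f_\xi}$. This is a well defined $^*$-homomorphism of $\Q(M)$, and the sequences $-d_{b\rs\xi}$ define its inverse. If $b$ and $b'$ first differ at $\xi$, then $\Phi_b$ and $\Phi_{b'}$ differ on $\Q_{f_{\xi+1}}$.
\end{proof}

\subsection{Nontrivial embeddings}
By \cite[Theorem A]{FHV}, every $\Cstar$-algebra of density at most $\aleph_1$ embeds into $\Q(H)$. Also, $\Q(H)$ embeds into $\Q(N)$. To see this, take isometries $s_i\in N$ with orthogonal ranges and a nonzero projection $e$ of finite trace. The normal embedding $e_{ij}\mapsto s_ies_j^*$ multiplies the trace by $\tau(e)$, so the preimage of $\K_\tau$ is $\K(H)$. Hence
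\begin{equation}\label{eq:universal}
\text{under $\CH$, every $\Cstar$-algebra of cardinality $\mathfrak c$ embeds into $\Q(N)$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:CH}(2)]
By \eqref{eq:universal}, $M\otimes(\ell^\infty/c_0)$ embeds into $\Q(N)$. Let $\Phi$ be the restriction of the embedding to $M\otimes1$. The commutant of $\Phi(M)$ in $\Phi(1)\Q(N)\Phi(1)$ contains uncountably many orthogonal nonzero projections. If $\Phi$ were trivial, with witness $\theta$, then $\theta$ would be normal. By Lemma~\ref{lem:JP}(2) applied in $\theta(1)N\theta(1)$, this commutant would embed into $N$. This is impossible, as $N$ has separable predual.
\end{proof}

\section{Approximate lifts}\label{s:approx}

In this section and in \S\S\ref{ss:statements}--\ref{ss:proofs} we fix a $^*$-homomorphism $\Psi\colon\B\to\Q(N)$. It need not be unital, and it need not vanish on $\K(H)$. We also fix an arbitrary map $F\colon\B_{\le1}\to N_{\le1}$ with $\pi F=\Psi$ on $\B_{\le1}$. A map $\phi$ with values in $N$ is an \emph{$\e$-lift on $X\subseteq\B$} if
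\[
\norm{\pi(\phi(x))-\Psi(x)}\le\e\qquad\text{for all contractions }x\in X.
\]
A sequence of maps $\phi_i$ is a \emph{$\sigma$-$\e$-lift on $X$} if for each contraction $x\in X$ this inequality holds for at least one $\phi_i$.

Write $H=\bigoplus_kH_k$, where $H_k$ is spanned by $k+1$ basis vectors. For $L\subseteq\NN$ let $q_L$ be the projection onto $\bigoplus_{k\in L}H_k$, and put
\[
D_L=\prod_{k\in L}\B(H_k)\subseteq\B,\qquad G_L=\prod_{k\in L}\mathcal U(H_k).
\]
Thus $G_L$ is the unitary group of $D_L$, with unit $q_L$. It is compact, and we give it Haar measure.

\subsection{From countably many lifts to one}
The following diagonalization goes back to Veli\v ckovi\'c \cite{Velickovic}. Its measure theoretic form is due to Fremlin, see \cite{FarahAQ}.

\begin{lemma}\label{lem:single}
Let $L$ be infinite, and let $\phi_i\colon G_L\to N_{\le1}$ be Borel maps forming a $\sigma$-$\e$-lift on $G_L$. Then there are an infinite $L'\subseteq L$ and a Borel map $G_{L'}\to N_{\le1}$ which is an $\e$-lift on a conull set.
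\end{lemma}

\begin{proof}
Partition $L$ into infinite sets $L_i$, and write $G_i=G_{L_i}$. Suppose that a Borel map $\phi$ into $N_{\le 1}$ is an $\e$-lift on a Borel set $A\subseteq G_i$ of positive measure. Countably many translates $\gamma A$ cover almost all of $G_i$, and $g\mapsto F(\gamma)\phi(\gamma^{-1}g)$ is an $\e$-lift on $\gamma A$, so we are done. Assume then that there are no such $i$, $A$ and $\phi$.

Put $T_{-1}=G_L$. We construct $h_i\in G_i$ and compact sets $T_i\subseteq\prod_{j>i}G_j$ of positive measure such that $\{h_i\}\times T_i\subseteq T_{i-1}$ and
\begin{equation}\label{eq:bad}
\norm{\pi\big(\phi_i(h_0,\dots,h_i,t)F(q_{L_i})\big)-\Psi(h_i)}>\e\qquad\text{for all }t\in T_i.
\end{equation}
Given $T_{i-1}$, let $A$ be the set of $h\in G_i$ for which the section $(T_{i-1})_h$ has positive measure. This is a Borel set of positive measure. For $h\in A$ let $\phi(h)$ be the average of $\phi_i(h_0,\dots,h_{i-1},h,t)F(q_{L_i})$ over $t\in(T_{i-1})_h$. The map $\phi$ is Borel, so by assumption $\norm{\pi(\phi(h_i))-\Psi(h_i)}>\e$ for some $h_i\in A$. By Lemma~\ref{lem:nu}(3), the Borel set of $t\in(T_{i-1})_{h_i}$ satisfying the inequality in \eqref{eq:bad} has positive measure. Let $T_i$ be a compact subset of it of positive measure.

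Let $g=(h_i)_i\in G_L$. As $T_i$ is closed, it contains $(h_j)_{j>i}$. Since $gq_{L_i}=h_i$, \eqref{eq:bad} gives $\norm{\pi(\phi_i(g))-\Psi(g)}>\e$ for every $i$, a contradiction.
\end{proof}

\subsection{From measurable lifts to completely positive ones}
Averaging an approximate representation into a positive definite function is a standard device, see \cite{BOT}. To obtain a linear map, we show that this function is concentrated on the defining representations of the groups $\mathcal U(H_k)$.

\begin{lemma}\label{lem:cp}
Let $\phi\colon G_L\to N_{\le1}$ be a Borel map which is an $\e$-lift on a conull set. Then there is a normal cpc map $D_L\to N$ which is a $62\e$-lift on $D_L$.
\end{lemma}

\begin{proof}
Write $G=G_L$, and let $\lambda$ be its right regular representation. Represent $N$ normally and faithfully on a separable Hilbert space $\mathcal H$. Define a contraction $V\colon\mathcal H\to L^2(G)\otimes\mathcal H$ by $(V\xi)(h)=\phi(h)\xi$. It intertwines the actions of $N'$, so $\Lambda(T)=V^*(T\otimes1)V$ defines a normal cpc map $\Lambda\colon\B(L^2(G))\to N$. We have $\Lambda(\lambda(g))=\int\phi(h)^*\phi(hg)\,dh$. By Lemma~\ref{lem:nu}(3),
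\begin{equation}\label{eq:pd}
\norm{\pi\Lambda(\lambda(g))-\Psi(g)}\le2\e\qquad\text{for all }g\in G.
\end{equation}

Call the representations $g\mapsto g_k$ on $H_k$, for $k\in L$, \emph{standard}. Let $P$ be the projection of $L^2(G)$ onto the sum of their isotypic components. The map $g\mapsto\lambda(g)P$ extends to a normal $^*$-homomorphism $\lambda_0$ on $D_L$. We will show that
\begin{equation}\label{eq:small}
\norm{\pi\Lambda(1-P)}\le60\e.
\end{equation}
This suffices. Indeed, the completely positive map $T\mapsto\pi\Lambda((1-P)T(1-P))$ then has norm at most $60\e$. So by \eqref{eq:pd} $\Lambda\lambda_0$ is a $62\e$-lift on $G$, and by the Russo--Dye theorem it is a $62\e$-lift on $D_L$.

Let $I$ index the basis vectors in the range of $q_L$, and let $\TT^I\subseteq G$ be the group of diagonal unitaries. Its characters are the weights $\chi\in\bigoplus_I\mathbb Z$. Let $\delta_i$, for $i\in I$, be the coordinate weights. Let $E$ be the projection onto the sum of the weight spaces of $\lambda$ for all weights other than the $\delta_i$.

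\begin{claim}
$\int\lambda(g)E\lambda(g)^*\,dg\ge\frac13(1-P)$.
\end{claim}

To prove this, let $\sigma$ be an irreducible representation of $G$ which is not standard, with weight spaces $W(\chi)$. It factors through a finite product of unitary groups. On the isotypic component of $\sigma$ the integral is the scalar $1-\sum_i\dim W(\delta_i)/\dim\sigma$. For distinct $a,b\in I$ in the same block, let $X_{ab}$ be the corresponding root operator of $\sigma$. It maps $W(\chi)$ into $W(\chi+\delta_a-\delta_b)$. Suppose that a nonzero $\xi\in W(\delta_i)$ is annihilated by all $X_{ab}$ with $b\ne i$. If the blocks are ordered so that $i$ comes first in its block, then $\xi$ is a highest weight vector of weight $\delta_i$, and $\sigma$ is standard. So there is no such $\xi$, and
\[
\dim W(\delta_i)\le\sum_{a,\ b\notin\{i,a\}}\dim W(\delta_i+\delta_a-\delta_b).
\]
Each weight on the right has a negative coordinate, and arises from at most two triples $(i,a,b)$. Summing over $i$, we see that $m=\sum_i\dim W(\delta_i)$ satisfies $m\le2(\dim\sigma-m)$. The claim follows.

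Now choose independently a uniformly random subset $J\subseteq I$, and Haar distributed $w\in\TT^I$ and $\zeta\in\TT$. Let $u\in\TT^I$ equal $w$ on $J$ and $1$ off $J$, and let $v=wu^{-1}$. In the group algebra $\mathbb C[G]$, with $|a|^2=a^*a$ and with $1$ denoting the unit of $G$, consider
\[
r=\big|([u]-[1])([v]-[1])\big|^2+\big|[\zeta1]-\zeta[1]\big|^2 .
\]
The $\ell^1$-norm of $r$ is at most $20$, and $r$ is in the kernel of the canonical map $\mathbb C[G]\to D_L$. The same is true of its conjugates. By \eqref{eq:pd},
\begin{equation}\label{eq:relation}
\norm{\pi\Lambda\big(\lambda(g)\lambda(r)\lambda(g)^*\big)}\le40\e\qquad\text{for all }g\in G.
\end{equation}
We check that the expectation of $\lambda(r)$ is at least $2E$. If the support of $\chi$ has two or more points, then with probability at least $\frac12$ it meets both $J$ and $I\setminus J$. Conditionally on such a $J$, the expectation of $|\chi(u)-1|^2|\chi(v)-1|^2$ is $4$. If the support has at most one point and $\chi$ is not a coordinate weight, then the sum of the coordinates of $\chi$ is not $1$. In this case the expectation of $|\chi(\zeta1)-\zeta|^2$ is $2$.

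By the claim, the average of $\lambda(g)\lambda(r)\lambda(g)^*$ over $g$ and $r$ dominates $\frac23(1-P)$. Now \eqref{eq:relation} and Lemma~\ref{lem:nu}(3) give \eqref{eq:small}.
\end{proof}

\subsection{From completely positive lifts to $^*$-homomorphisms}

\begin{proposition}\label{prop:trivial}
Suppose that for every $\e>0$ there is a normal cpc $\e$-lift on $\B$. Then $\Psi$ is trivial, and the witness $\theta$ is normal.
\end{proposition}

\begin{proof}
Take isometries $s_i\in N$ with $\sum_is_is_i^*=1$. Let $\rho\colon\B\to N$ be the unital normal $^*$-homomorphism with $\rho(e_{ij})=s_is_j^*$, and put $\dot\rho=\pi\rho$ and $p=\Psi(1)$.

Every normal cpc map $\psi\colon\B\to N$ has the form $V^*\rho(\cdot)V$ with $V\in N_{\le1}$. Indeed, $C=\sum_{i,j}2^{-i-j}s_i\psi(e_{ij})s_j^*$ is positive, and the elements $a_i=2^iC^{1/2}s_i$ satisfy $a_i^*a_j=\psi(e_{ij})$. As $\sum_ia_i^*a_i\le1$, the series $V=\sum_is_ia_i$ converges strongly, and $V^*\rho(e_{ij})V=\psi(e_{ij})$.

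For $v\in\Q(N)p$ put
\[
\operatorname{def}(v)=\sup\{\norm{\dot\rho(u)v-v\Psi(u)}:u\in\B\text{ unitary}\}.
\]
Suppose that $\psi=V^*\rho(\cdot)V$ is an $\e$-lift, and let $w=\pi(V)p$. Then $\norm{w^*\dot\rho(x)w-\Psi(x)}\le\e$ on $\B_{\le1}$. Expanding $|\dot\rho(u)w-w\Psi(u)|^2$ gives four terms, each within $\e$ of $\pm p$, so $\operatorname{def}(w)\le2\sqrt\e$. With $\eta_k=2^{-k}/30$, we can thus find contractions $w_k\in\Q(N)p$ such that
\[
\operatorname{def}(w_k)\le\eta_k\qquad\text{and}\qquad\norm{w_k^*w_k-p}\le\eta_k.
\]

Let $v_0=w_0$. Suppose that $v_k\in\Q(N)p$ is a contraction with $\operatorname{def}(v_k)\le\eta_k$. The commutator of $v_kw_{k+1}^*$ with $\dot\rho(x)$ has norm at most $\eta_k+\eta_{k+1}<2\eta_k$ when $x$ is a unitary, and hence for all $x\in\B_{\le1}$. By Lemma~\ref{lem:JP}(1) there is a contraction $y\in\rho(\B)'\cap N$ with $\norm{\pi(y)-v_kw_{k+1}^*}\le6\eta_k$. Put $v_{k+1}=\pi(y)w_{k+1}$. Then $\operatorname{def}(v_{k+1})\le\eta_{k+1}$ and $\norm{v_{k+1}-v_k}\le7\eta_k$.

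The limit $v$ of the $v_k$ satisfies $\dot\rho(x)v=v\Psi(x)$ for all $x$, and $\norm{v-w_0}\le14\eta_0$. So $\norm{v^*v-p}\le29\eta_0<1$. Thus $v^*v$ is invertible in $p\Q(N)p$, and it commutes with $\Psi(\B)$. The element $w=v(v^*v)^{-1/2}$ satisfies $w^*w=p$ and $\dot\rho(x)w=w\Psi(x)$. The projection $ww^*$ commutes with $\dot\rho(\B)$, so by Lemma~\ref{lem:JP}(2) it is $\pi(e)$ for a projection $e\in\rho(\B)'\cap N$. With $\theta(x)=e\rho(x)$ we get $\pi(\theta(x))=w\Psi(x)w^*$.
\end{proof}

\section{The consequences of the Open Coloring Axiom}\label{s:FA}

\subsection{A lifting theorem I: statements}\label{ss:statements}

\begin{theorem}\label{thm:lifting}
Assume $\OCA$. Every $^*$-homomorphism $\Psi\colon\B\to\Q(N)$ is trivial, and the witness $\theta$ is normal.
\end{theorem}

The axiom is used in the next two lemmas. We state them, deduce the theorem, and prove them in \S\ref{ss:proofs}.

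\begin{lemma}\label{lem:sigma}
Assume $\OCA$ and let $\e>0$. There are an infinite $L\subseteq\NN$ and Borel maps $\phi_i\colon G_L\to N_{\le1}$ forming a $\sigma$-$3\e$-lift on $G_L$.
\end{lemma}

\begin{lemma}\label{lem:glue}
Assume $\OCA$ and let $\e>0$. Suppose that for every $f\in\up$ there is a normal cpc map $\psi_f\colon\B\to N$ which is an $\e$-lift on $S_f$. Then there is a normal cpc $7\e$-lift on $\B$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Fix $\e>0$. By Lemmas~\ref{lem:sigma}, \ref{lem:single} and~\ref{lem:cp}, applied with a smaller constant, there are an infinite $L$ and a normal cpc map $\psi\colon D_L\to N$ which is an $\e$-lift on $D_L$.

We transfer $\psi$ by Farah's isometry trick \cite{FarahC}. Take any partition of $\NN$ into finite intervals, and let $\mathbb E$ be the normal conditional expectation of $\B$ onto its block diagonal operators. There is an isometry $s\in\B$ which maps the blocks into distinct spaces $H_k$ with $k\in L$. Then
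\[
\psi_{\mathbb E}(x)=F(s)^*\psi(s\mathbb E(x)s^*)F(s)
\]
defines a normal cpc map on $\B$ with $\norm{\pi\psi_{\mathbb E}-\Psi\mathbb E}\le\e$.

Let $f\in\up$, with intervals $[m_j,m_{j+1})$ and corresponding expectation $\mathbb E$. Take an integer $l\ge\max(2,2/\e)$. For $c<l$, let $\mathbb E_c$ be the expectation for the coarser partition which cuts only at the points $m_j$ with $j\equiv c\pmod l$. Two adjacent intervals of $f$ are separated by exactly one of these $l$ partitions. Since every $x\in S_f$ is block tridiagonal,
\[
\frac1l\sum_{c<l}\mathbb E_c(x)=x-\frac1l\big(x-\mathbb E(x)\big).
\]
Hence $\frac1l\sum_c\psi_{\mathbb E_c}$ is a normal cpc $2\e$-lift on $S_f$. By Lemma~\ref{lem:glue} there is a normal cpc $14\e$-lift on $\B$. As $\e$ was arbitrary, Proposition~\ref{prop:trivial} applies.
\end{proof}

\subsection{A lifting theorem II: proofs}\label{ss:proofs}

The first coloring is modeled on the ones used for treelike almost disjoint families in \cite{Velickovic}, \cite{FarahC} and \cite[Chapter 5]{Thesis}.

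\begin{proof}[Proof of Lemma~\ref{lem:sigma}]
Choose finite $\e$-dense sets $X_k\subseteq\mathcal U(H_k)$, and let $\X=\prod_kX_k\subseteq\B$, with the product topology. Fix a second decomposition of $H$, indexed by the binary tree, in which the summand at $s\in2^{<\omega}$ is a copy of $H_{|s|}$. For $r\in2^\NN$, let $V_r\in\B$ be the isometry which maps each $H_k$ identically onto the summand at $r\rs k$. For $x\in\X$ put
\[
a(r,x)=F(V_rxV_r^*),\qquad b(r)=F(V_rV_r^*).
\]
Give $X=2^\NN\times\X$ the topology induced by $(r,x)\mapsto(r,x,a(r,x),b(r))$, using the $\sigma$-strong$^*$ topology on $N_{\le1}$. Say that $(r,x)$ and $(r',x')$ are \emph{linked} if $r\ne r'$, and $x_k=x'_k$ whenever $r\rs k=r'\rs k$. Put this pair in $K^n$ if it is linked and
\[
\nu_n\big(a(r,x)b(r')-b(r)a(r',x')\big)>\e\quad\text{or}\quad\nu_n\big(a(r',x')b(r)-b(r')a(r,x)\big)>\e.
\]
Being linked is an open condition. By Lemma~\ref{lem:nu}(1), the sets $K^n$ are open and decreasing.

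Suppose that $Y\subseteq X$ has size $\aleph_1$ and $[Y]^2\subseteq K^0$. Its elements are pairwise linked. So there is a contraction $z\in\B$, block diagonal for the second decomposition, such that $zV_rV_r^*=V_rV_r^*z=V_rxV_r^*$ for all $(r,x)\in Y$. Then $b(r)F(z)-a(r,x)$ and $F(z)b(r)-a(r,x)$ belong to $\K_\tau$. There are $n$ and an infinite $Y'\subseteq Y$ on which $\nu_n$ is at most $\e/2$ on both differences. For $(r,x),(r',x')\in Y'$, both $a(r,x)b(r')$ and $b(r)a(r',x')$ are within $\e/2$ of $b(r)F(z)b(r')$ in the seminorm $\nu_n$. Hence $[Y']^2\cap K^n=\emptyset$. By Lemma~\ref{lem:OCA}, $X=\bigcup_nY_n$ with $[Y_n]^2\cap K^n=\emptyset$.

Write $Y_n^r=\{x:(r,x)\in Y_n\}$. For a nonempty clopen $W\subseteq\X$, let $R_{n,W}$ be the set of $r$ such that $Y_n^r\cap W$ is dense in $W$. In the second countable topology induced by $r\mapsto(r,b(r))$, each $R_{n,W}$ has only countably many isolated points. Fix $r\in2^\NN$ which is not an isolated point of any of these countably many sets.

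\begin{claim}
If $r\in R_{n,W}$, then there is a Borel map $\X\to N_{\le1}$ which is a $2\e$-lift on $Y_n^r\cap W$.
\end{claim}

To prove this, choose $r_j\in R_{n,W}\setminus\{r\}$ with $b(r_j)\to b(r)$. For $x\in W$, density provides $y_j(x)\in Y_n^{r_j}\cap W$ such that $(r,x)$ and $(r_j,y_j(x))$ are linked. This requirement involves finitely many coordinates of $x$, so we can choose $y_j$ locally constant. Consider
\[
C=\big\{(x,c)\in W\times N_{\le1}:\nu_n\big(c\,b(r_j)-b(r)a(r_j,y_j(x))\big)\le\e\text{ for all }j\big\}.
\]
This set is compact when $N_{\le1}$ carries the weak topology. Let $\gamma$ be a Borel uniformization of $C$, extended by $0$ to all of $\X$.

Let $x\in Y_n^r\cap W$. Then $(x,a(r,x))\in C$, because $[Y_n]^2\cap K^n=\emptyset$. Therefore $\nu_n((\gamma(x)-a(r,x))b(r_j))\le2\e$ for all $j$, and by lower semicontinuity $\nu_n((\gamma(x)-a(r,x))b(r))\le2\e$. So
\[
\norm{\pi(\gamma(x))\Psi(V_rV_r^*)-\Psi(V_rxV_r^*)}\le2\e.
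\]
Multiplying by $\Psi(V_r)^*$ on the left and $\Psi(V_r)$ on the right, we see that $x\mapsto F(V_r)^*\gamma(x)F(V_r)$ is as claimed.

Every $x\in\X$ lies in some $Y_n^r$. Unless it lies on the boundary of the closure of $Y_n^r$, which is nowhere dense, it has a clopen neighborhood $W$ with $r\in R_{n,W}$. So the claim gives Borel maps $\phi_i'$ forming a $\sigma$-$2\e$-lift on a comeager subset of $\X$. Let $L$ and $t$ be given by Lemma~\ref{lem:comeager} for this subset. Choose a Borel map $\kappa\colon G_L\to\prod_{k\in L}X_k$ with $\norm{\kappa(g)-g}\le\e$. The maps $\phi_i(g)=\phi'_i(\kappa(g)+t)F(q_L)$ form a $\sigma$-$3\e$-lift on $G_L$.
\end{proof}

The second coloring plays the role of the uniformization of coherent families of unitaries in \cite{FarahC}. Working with cpc maps lets us take weak limits.

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Give $\up$ the topology induced by $f\mapsto(f,(\psi_f(e_{ij}))_{i,j})$, using the weak topology on $N_{\le1}$. Put $\{f,g\}$ in $K^n$ if there is a contraction $x\in S_f\cap S_g\cap\B_n$, with finitely many nonzero entries, such that
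\[
\nu_n(\psi_f(x)-\psi_g(x))>6\e.
\]
These sets are open and decreasing.

Let $Y\subseteq\up$ have size $\aleph_1$, and let $h\in\up$ be a $\le^*$-bound for it. For $f\in Y$, the map $\pi(\psi_f-\psi_h)$ has norm at most $2\e$ on $S_f\cap S_h$, and $S_f\cap\B_n\subseteq S_h$ for large $n$. By Lemma~\ref{lem:uniform} there is $n$ such that $\nu_n(\psi_f(x)-\psi_h(x))\le3\e$ for all contractions $x\in S_f\cap\B_n$. One $n$ works for all $f$ in an infinite set $Y'\subseteq Y$, and then $[Y']^2\cap K^n=\emptyset$. By Lemma~\ref{lem:OCA}, $\up=\bigcup_nY_n$ with $[Y_n]^2\cap K^n=\emptyset$.

There is $n$ such that every $g\in\up$ is dominated on $[n,\infty)$ by a member of $Y_n$. Otherwise pick a counterexample $g_n$ for each $n$; the function $i\mapsto\max_{n\le i}g_n(i)$ then belongs to no $Y_n$. For this $n$, the union of the spaces $S_f\cap\B_n$ over $f\in Y_n$ is norm dense in $\B_n$.

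Choose $f_j\in Y_n$ with $f_j(n)\ge j$. Every finite matrix in $\B_n$ belongs to $S_{f_j}$ for all large $j$. Take a point-weak cluster point of the restrictions of the $\psi_{f_j}$ to $\K(H)$. It extends to a normal cpc map $\psi$ on $\B=\K(H)^{**}$.

Let $f\in Y_n$, and let $x\in S_f\cap\B_n$ be a contraction. If $x$ is a finite matrix, then $\nu_n(\psi_{f_j}(x)-\psi_f(x))\le6\e$ for large $j$, and so $\nu_n(\psi(x)-\psi_f(x))\le6\e$. The same holds for general $x$, since $p_kxp_k\to x$ weakly and both maps are normal. Thus $\psi$ is a $7\e$-lift on each $S_f\cap\B_n$ with $f\in Y_n$, and by density on $\B_n$. If $s$ is an isometry with $ss^*=1-p_n$, then $x\mapsto F(s)^*\psi(sxs^*)F(s)$ is a normal cpc $7\e$-lift on $\B$.
\end{proof}

\subsection{Consequences I: Trivial homomorphisms and automorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Phi\colon M\to\Q(N)$ be a nonzero $^*$-homomorphism, and let $t_i$, $\alpha$ and $\beta$ be as in \S\ref{ss:pinf}. By Theorem~\ref{thm:lifting} there are a normal $^*$-homomorphism $\rho\colon\B\to N$ and $v\in\Q(N)$ with $v^*v=\Phi(1)$ and $\pi\rho=v\Phi(\beta(\cdot))v^*$. Put $e=\rho(1)$ and $\Phi'=v\Phi(\cdot)v^*$. Then $\Phi'$ is a unital $^*$-homomorphism from $M$ to $\Q(eNe)$, and $\Phi'\beta=\pi\rho$.

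The range of $\Phi'\alpha$ commutes with $\pi(\rho(\B))$. By Lemma~\ref{lem:JP}(2), applied in $eNe$, there is a $^*$-homomorphism $\theta_1\colon M\to\rho(\B)'\cap eNe$ with $\pi\theta_1=\Phi'\alpha$. Define $\theta(x)=\theta_1(x)\rho(e_{00})$ and $w=v\Phi(t_0)$. Then $\theta$ is a $^*$-homomorphism, $w^*w=\Phi(1)$, and
\[
\pi(\theta(x))=\Phi'(\alpha(x)\beta(e_{00}))=\Phi'(t_0xt_0^*)=w\Phi(x)w^*.\qedhere
\]
\end{proof}

The uniqueness statements in Theorem~\ref{thm:factors} hold in $\ZFC$. If $M$ and $N$ are $\mathrm{II}_\infty$ factors and a normal $^*$-homomorphism $\theta\colon M\to N$ sends finite projections to finite projections, we write $\dot\theta\colon\Q(M)\to\Q(N)$ for the induced map.

\begin{lemma}\label{lem:unique}
Let $M$ and $N$ be $\mathrm{II}_\infty$ factors with separable preduals. Let $\theta,\theta'\colon M\to N$ be unital normal $^*$-homomorphisms sending finite projections to finite projections.
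\begin{enumerate}
\item If $\dot\theta$ and $\dot\theta'$ are unitarily equivalent, then so are $\theta$ and $\theta'$.
\item $\dot\theta$ is an isomorphism if and only if $\theta$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\dot\theta'=\Ad u\circ\dot\theta$, and consider $\Theta=\theta\oplus\theta'\colon M\to M_2(N)$. The matrix with $u$ in the lower left corner and $0$ elsewhere commutes with $\pi(\Theta(M))$. By Lemma~\ref{lem:JP}(2) it lifts to a partial isometry in $\Theta(M)'\cap M_2(N)$ with initial projection $1\oplus0$ and final projection $0\oplus1$. Its lower left entry is a unitary of $N$ intertwining $\theta$ and $\theta'$.

(2) Isomorphisms preserve finiteness of projections, which gives one direction. Suppose that $\dot\theta$ is an isomorphism. As $M$ is a factor, $\theta$ is injective. Let $\rho=\theta\beta$ and $y\in\rho(\B)'\cap N$. The element $\dot\theta^{-1}(\pi(y))$ commutes with $\pi(\beta(\B))$. By Lemma~\ref{lem:JP}(2) in $M$, it is $\pi(m)$ for some $m\in\beta(\B)'\cap M$. Then $\theta(m)-y$ lies in $\rho(\B)'\cap\K_\tau=0$. So the von Neumann algebra $\theta(M)$ contains both $\rho(\B)$ and $\rho(\B)'\cap N$, and equals $N$.
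\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factors}]
By Theorem~\ref{thm:main}, $\Phi\circ\pi\colon M\to\Q(N)$ is trivial, with witnesses $\theta_0$ and $w$. The map $\theta_0$ is normal by \S\ref{ss:pinf}. It sends finite projections into $\K_\tau$, hence to finite projections. Since $\pi(\theta_0(1))=ww^*\ne0$, the projection $\theta_0(1)$ is infinite, and there is an isometry $s\in N$ with $ss^*=\theta_0(1)$. Then $\theta=s^*\theta_0(\cdot)s$ is unital, $u=\pi(s)^*w$ is a unitary, and $\dot\theta=\Ad u\circ\Phi$.

The other assertions about $\theta$ are Lemma~\ref{lem:unique}. Together they show that $\theta\mapsto\dot\theta$ induces a bijective group homomorphism from $\Out(M)$ to $\Out(\Q(M))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:answer}]
If $\theta$ is an outer automorphism of $M$, then $\dot\theta$ is outer by Lemma~\ref{lem:unique}(1). This applies to $R\vt\B$. The second assertion follows from Theorems~\ref{thm:factors} and~\ref{thm:CH}, since $\Q(M)$ has only $\mathfrak c$ unitaries.

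Ioana, Peterson and Popa \cite{IPP} constructed $\mathrm{II}_1$ factors $P$ with separable predual whose fundamental group and outer automorphism group are both trivial. Every automorphism of $P\vt\B$ then preserves the trace. After an inner perturbation it fixes $1\otimes\B$ pointwise, and so it is inner.
\end{proof}

\subsection{Consequences II: Embeddings and non-embeddings}

\begin{theorem}\label{thm:emb}
Let $P_1$ and $P_2$ be $\mathrm{II}_1$ factors with separable preduals, and let $M_i=P_i\vt\B$.
\begin{enumerate}
\item Under $\CH$, $\Q(M_1)$ embeds into $\Q(M_2)$.
\item Under $\OCA$, $\Q(M_1)$ embeds into $\Q(M_2)$ if and only if $P_1$ embeds unitally into an amplification $P_2^t$, for some $0<t<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is \eqref{eq:universal}. For (2), an embedding $\Phi$ gives, by Theorem~\ref{thm:main}, a nonzero normal $^*$-homomorphism $\theta\colon M_1\to M_2$ sending finite projections to finite projections. It is injective, and it embeds $P_1$ unitally into the corner of $M_2$ defined by the finite projection $\theta(1\otimes e_{00})$.

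Conversely, a unital embedding $P_1\to P_2^t$ preserves the normalized traces. So it extends to a normal embedding $M_1\to P_2^t\vt\B\cong M_2$ which scales the trace. By Lemma~\ref{lem:nu}(2) this induces an embedding of the quotients.
\end{proof}

The amplifications of $R$ are injective, and so are their von Neumann subalgebras. As $L(\mathbb F_2)$ is not injective, we obtain the independence result stated in the introduction.

Finally, a type III factor with separable predual has only one nonzero normal representation on a separable Hilbert space, up to unitary equivalence. Theorem~\ref{thm:main} therefore gives the following counterpart of the Weyl--von Neumann--Voiculescu theorem, in which no liftability is assumed.

\begin{theorem}
Assume $\OCA$, and let $M$ be a type $\mathrm{III}$ factor with separable predual. Any two unital $^*$-homomorphisms $M\to\Q(H)$ are unitarily equivalent.\qed
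\end{theorem}

\section{Some open questions}\label{s:q}

Proper infiniteness of the domain enters twice: in the isometry trick, and in the fact that a corner of $M$ is a copy of $M$ with an infinite amplification inside $M$. Neither is available in a $\mathrm{II}_1$ factor.

\begin{question}
Does $\OCA$ imply that every $^*$-homomorphism $R\to\Q(H)$ is trivial?
\end{question}

The main use of the separability of $N_*$ is to make the two spaces colored in \S\ref{ss:proofs} separable and metrizable.

\begin{question}
Does the Proper Forcing Axiom imply the conclusion of Theorem~\ref{thm:main} for every $\sigma$-finite $\mathrm{II}_\infty$ factor $N$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AFT} V. Alekseev, I. Farah and A. Thom, \emph{Ulam stability for classes of nuclear $\Cstar$-algebras}, arXiv:2606.03757.

\bibitem{Breuer} M. Breuer, \emph{Fredholm theories in von Neumann algebras I, II}, Math. Ann. 178 (1968), 243--254, and 180 (1969), 313--325.

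\bibitem{BDF} L. G. Brown, R. G. Douglas and P. A. Fillmore, \emph{Extensions of $\Cstar$-algebras and $K$-homology}, Ann. of Math. 105 (1977), 265--324.

\bibitem{BOT} M. Burger, N. Ozawa and A. Thom, \emph{On Ulam stability}, Israel J. Math. 193 (2013), 109--129.

\bibitem{CF} S. Coskey and I. Farah, \emph{Automorphisms of corona algebras, and group cohomology}, Trans. Amer. Math. Soc. 366 (2014), 3611--3630.

\bibitem{EV} C. J. Eagle and A. Vignati, \emph{Saturation and elementary equivalence of $\Cstar$-algebras}, J. Funct. Anal. 269 (2015), 2631--2664.

\bibitem{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. 123 (1986), 269--300.

\bibitem{FarahAQ} I. Farah, \emph{Analytic quotients}, Mem. Amer. Math. Soc. 148 (2000), no. 702.

\bibitem{FarahC} I. Farah, \emph{All automorphisms of the Calkin algebra are inner}, Ann. of Math. 173 (2011), 619--661.

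\bibitem{Survey} I. Farah, S. Ghasemi, A. Vaccaro and A. Vignati, \emph{Corona rigidity}, Bull. Symb. Log. (2025), arXiv:2201.11618.

\bibitem{FHV} I. Farah, I. Hirshberg and A. Vignati, \emph{The Calkin algebra is $\aleph_1$-universal}, Israel J. Math. 237 (2020), 287--309.

\bibitem{FF} J. Feldman and J. M. G. Fell, \emph{Separable representations of rings of operators}, Ann. of Math. 65 (1957), 241--249.

\bibitem{IPP} A. Ioana, J. Peterson and S. Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. 200 (2008), 85--153.

\bibitem{JP} B. E. Johnson and S. K. Parrott, \emph{Operators commuting with a von Neumann algebra modulo the set of compact operators}, J. Funct. Anal. 11 (1972), 39--61.

\bibitem{KW} V. Kaftal and G. Weiss, \emph{Compact derivations relative to semifinite von Neumann algebras}, J. Funct. Anal. 62 (1985), 202--220.

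\bibitem{Kechris} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{MV} P. McKenney and A. Vignati, \emph{Forcing axioms and coronas of $\Cstar$-algebras}, J. Math. Log. 21 (2021), arXiv:1806.09676.

\bibitem{Moore} J. T. Moore, \emph{Some remarks on the Open Coloring Axiom}, Ann. Pure Appl. Logic 172 (2021), 102912.

\bibitem{PW} N. C. Phillips and N. Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. 139 (2007), 185--202.

\bibitem{PR} S. Popa and F. R\u adulescu, \emph{Derivations of von Neumann algebras into the compact ideal space of a semifinite algebra}, Duke Math. J. 57 (1988), 485--518.

\bibitem{Takesaki} M. Takesaki, \emph{Theory of operator algebras I}, Springer, 1979.

\bibitem{Todorcevic} S. Todor\v cevi\'c, \emph{Partition problems in topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.

\bibitem{UlamNuc} \emph{Ulam stability characterizes nuclearity for $\Cstar$-algebras}, preprint, arXiv:2612.17058.

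\bibitem{Vaccaro} A. Vaccaro, \emph{Trivial endomorphisms of the Calkin algebra}, Israel J. Math. 247 (2022), 873--903.

\bibitem{Velickovic} B. Veli\v ckovi\'c, \emph{OCA and automorphisms of $\mathcal P(\omega)/\mathrm{fin}$}, Topology Appl. 49 (1993), 1--13.

\bibitem{Thesis} A. Vignati, \emph{Logic and $\Cstar$-algebras: set theoretical dichotomies in the theory of continuous quotients}, Ph.D. thesis, York University, 2017, arXiv:1706.06393.

\bibitem{VigRig} A. Vignati, \emph{Rigidity conjectures for continuous quotients}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), arXiv:1812.01306.

\end{thebibliography}

\end{document}
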